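# Explicit 3XOR instances with the optimal Sum-of-Squares gap at linear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ we construct strongly explicit 3XOR instances on $N$ variables in which no assignment satisfies more than a $\frac12+\varepsilon$ fraction of the equations, yet the Sum-of-Squares relaxation of degree $\Omega_\varepsilon(N)$ has value $1$. This matches the Grigoriev–Schoenebeck bound for random instances and answers a question of Hopkins and Lin. The proof uses the idea of Dikstein and Dinur that a small amount of agreement among local views comes from a covering space.

## 1. Introduction

For variables $Y_1,\dots,Y_N$ over $\mathbb F_2$, put $\chi_I=(-1)^{\sum_{i\in I}Y_i}$. A *pseudo-expectation of degree $D$* is a real linear functional $\tilde{\mathbb E}$ on the span of $\{\chi_I:|I|\le D\}$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le D/2$. It *satisfies* the equation $\sum_{i\in J}Y_i=c$ if $\tilde{\mathbb E}[\chi_J\chi_I]=(-1)^c\,\tilde{\mathbb E}\chi_I$ whenever $|I|+|J|\le D$. If it satisfies every equation of a system, then the degree-$D$ Sum-of-Squares (SoS) relaxation has value 1.

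### Previous results

In this table, $\mu>0$ is a small constant and $\varepsilon>0$ is arbitrary.

| Source | Instances | SoS value | True value | Degree |
|---|---|---|---|---|
| Grigoriev, Schoenebeck [Gri01, Sch08] | random | 1 | $\le\frac12+\varepsilon$ | $\Omega(N)$ |
| Dinur–Filmus–Harsha–Tulsiani [DFHT21] | explicit | 1 | $\le1-\mu$ | $\Omega(\sqrt{\log N})$ |
| Hopkins–Lin [HL22] | explicit | 1 | $\le1-\mu$ | $\Omega(N)$ |
| Golowich–Kaufman [GK23] | strongly explicit | 1 | $\le1-\mu$ | $\Omega(N)$ |
| **This paper** | **strongly explicit** | **1** | $\le\frac12+\varepsilon$ | $\Omega(N)$ |

Following a question in [DFHT21], Hopkins and Lin list the explicit gap $1$ versus $\frac12+\varepsilon$ as an open problem. Both papers note that PCP reductions [Tul09] give a gap of $1-\varepsilon$ versus $\frac12+\varepsilon$, which loses perfect completeness.

Such reductions also enlarge the instance, so they do not preserve linear degree. Parallel repetition has polynomial blow-up. The shortest known two-query PCPs with small soundness still lose a polylogarithmic factor [BMVY25, DOV26]. This includes the recent construction of Dikstein, Dinur, Hopkins and Singer, as described in [GJ26].

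### New results

**Theorem 1.** For every $\varepsilon>0$ there are $c,C>0$ such that, for all large $N$, there is a 3XOR system on $N$ variables with the following properties.

1. No assignment satisfies more than a $\frac12+\varepsilon$ fraction of the equations.
2. A pseudo-expectation of degree at least $cN$ satisfies every equation.
3. The equations are distinct, each has three distinct variables, and each variable occurs at most $C$ times.
4. The $i$-th equation can be computed deterministically in time $\operatorname{polylog}N$.

The constant $\frac12$ and the linear degree are both optimal. Replacing each equation by four clauses gives the optimal gap $1$ versus $\frac78+\varepsilon$ for 3SAT.

Theorem 1 is the case $q=1$ of a more general statement. A *$q$-constraint* is a conjunction of $q^2$ equations $x_i+y_j+z_{ij}=c_{ij}$, for $i,j\in[q]$, on $q^2+2q$ distinct variables. This is the Samorodnitsky–Trevisan predicate [ST00].

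**Theorem 2.** For every fixed $q\ge1$, Theorem 1 holds for systems of $q$-constraints, with $2^{-q^2}+\varepsilon$ in place of $\frac12+\varepsilon$.

This value is again optimal, since a random assignment achieves $2^{-q^2}$. Our constants depend very poorly on $\varepsilon$. We also do not construct simplicial complexes with cosystole $\frac12-\varepsilon$, which [DFHT21] suggested as one route to such a gap.

### Method

Dinur's graph powering [Din07] amplifies gaps with linear blow-up, but Bogdanov showed that it can stall at value $\frac12$ [Bog05]. Dikstein and Dinur [DD23] explained his example as a double cover and suggested starting from instances without covers. Their main theorem concerns agreement tests on high-dimensional expanders. Its proof extracts short lists of local assignments, matches neighbouring lists by permutations, and corrects the permutations to a cover. (See also the independent work [BM24]. This approach underlies the PCPs of [BMVY25].)

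We carry out this plan for graph powering, on a graph that also supports SoS-hard linear systems.

- Sections 2 and 3 show that, on a two-sided Cayley graph of a $p$-group, every approximate cover with few sheets is close to the trivial cover.
- Section 4 deduces that powering on this graph reaches any constant soundness.
- Section 5 places a linear system with a small constant gap on the graph.
- Section 6 combines the two with a Hadamard encoding.

The only non-textbook result used without proof is the existence of product-expanding codes, stated in Section 5.

## 2. The graph

Fix a prime $p\ge17$. In Sections 2 and 3, all implied constants depend only on $p$.

For $m\ge2$, let $G$ be the group of matrices in $\mathrm{SL}_3(\mathbb F_p[t]/(t^m))$ that are upper unitriangular modulo $t$. Every element has a unique LDU decomposition. This gives an efficient indexing of $G$ and shows that
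$$n:=|G|=p^{8m-5}.$$
Write $e_{ij}(a)$ for the elementary matrices, and put
$$s_1=e_{12}(1),\qquad s_2=e_{23}(1),\qquad s_3=e_{31}(t).$$

These three elements generate $G$. Indeed, the identity $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ first gives $e_{13}(1)$, $e_{21}(t)$ and $e_{32}(t)$. Two further commutators take any $e_{ij}(a)$ to $e_{ij}(ta)$. This yields all unitriangular LDU factors. The diagonal factors come from the LDU decompositions of $e_{ij}(1)e_{ji}(b)$ with $i<j$ and $t\mid b$.

Let $S$ consist of the six permutations $l_i(g)=s_ig$ and $r_i(g)=gs_i$ of $G$. Our graph joins $g$ to $s(g)$ for each $s\in S$. Write $B(u,r)$ for its balls, so that $|B(u,r)|\le13^r$. The following words, called the *relators*, have length at most $p$ and act trivially on $G$:
$$s^p\ \ (s\in S),\qquad [l_i,[l_i,l_j]]\ \ (i\ne j),\qquad [l_i,r_j].$$

Let $\Lambda$ be a finite set. A *lift* of a permutation $s$ of $G$ is a permutation of $G\times\Lambda$ that maps the fibre over each $g$ onto the fibre over $s(g)$. A word in lifts *holds over $g$* if it fixes the fibre over $g$ pointwise.

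Call lifts $a_1,a_2,a_3$ of $l_1,l_2,l_3$ a *$\delta$-triple* if $a_i^p=1$ for each $i$, and the words $[a_i,[a_i,a_j]]$ all hold over at least a $1-\delta$ fraction of $G$. They act on real functions on $G\times\Lambda$, with the norm $\|f\|^2=\mathbb E_g\sum_\lambda f(g,\lambda)^2$. Put
$$Q_i=I-\frac1p\sum_{j=0}^{p-1}a_i^j,\qquad L=Q_1+Q_2+Q_3.$$
Each $Q_i$ is an orthogonal projection, so $0\le L\le3$.

The next lemma is an approximate form of a standard property (T) computation; see [EJ10].

**Lemma 3.** For a $\delta$-triple, if $\sum_\lambda f(g,\lambda)^2\le1$ for every $g$, then
$$\|Lf\|^2\ge\tfrac12\langle f,Lf\rangle-O(\delta).$$

*Proof.* Fix $i\ne j$. The relations $a_i^p=a_j^p=[a_i,[a_i,a_j]]=[a_j,[a_j,a_i]]=1$ define the Heisenberg group of order $p^3$.

In a one-dimensional representation of this group, $Q_i+Q_j\in\{0,1,2\}$. Every other irreducible representation has dimension $p$. There $a_i$ is diagonal with distinct eigenvalues and $a_j$ is a cyclic shift. Their unit fixed vectors have inner product $p^{-1/2}$, so $Q_i+Q_j\ge1-p^{-1/2}\ge\frac34$. Hence in every unitary representation,
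$$(Q_i+Q_j)^2\ge\tfrac34(Q_i+Q_j).$$

On $G\times\Lambda$, the operator $Q_i+Q_j$ is block diagonal over the cosets $\langle s_i,s_j\rangle g$. On all but a $p^3\delta$ fraction of these cosets the relations hold everywhere. Therefore
$$\|(Q_i+Q_j)f\|^2\ge\tfrac34\langle f,(Q_i+Q_j)f\rangle-O(\delta).$$
Sum over the three pairs and use $L^2=\sum_{i<j}(Q_i+Q_j)^2-L$. ∎

Take $|\Lambda|=1$ and $\delta=0$. The kernel of $L$ consists of the constants, and its other eigenvalues lie in $[\frac12,3]$. This has two consequences. By inversion in $G$, both also hold for right multiplication.

**(E1)** The average of the $3p$ left multiplications by $s_i^j$, for $1\le i\le3$ and $0\le j<p$, has norm at most $\frac56$ on functions of mean zero.

**(E2)** Let $\varphi$ be a function from $G$ to any set, with $\Pr_g[\varphi(s_ig)\ne\varphi(g)]\le\eta$ for each $i$. Then $\varphi$ is constant outside an $O(\eta)$ fraction of $G$.

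To get (E2), sum the inequality $\operatorname{Var}(1_Z)\le2\langle1_Z,L1_Z\rangle$ over the level sets $Z$ of $\varphi$. This gives $1-\sum_Z(|Z|/n)^2=O(\eta)$.

## 3. Approximate covers are nearly trivial

We first repair almost invariant sections, and then form a group of almost automorphisms. These two devices are adapted from Kun [Kun16] and Kun–Thom [KT19].

Given a $\delta$-triple, define the *defect* of a function $M:G\to\Lambda$ by
$$e(M)=\sum_{i=1}^3\Pr_g\big[a_i(g,M(g))\ne(s_ig,M(s_ig))\big].$$

**Lemma 4 (repair).** Suppose $|\Lambda|\le p$, and that $\delta>0$ and $e(M)$ are sufficiently small in terms of $p$. Then there is $M':G\to\Lambda$ with
$$e(M')=O(\sqrt\delta),\qquad \Pr_g[M(g)\ne M'(g)]=O\big(e(M)+\sqrt\delta\big).$$

The important feature is that the bound on $e(M')$ does not depend on $e(M)$.

*Proof.* Let $f_0$ be the indicator of the graph of $M$. Put $f_{j+1}=(I-L/3)f_j$ and $E_j=\langle f_j,Lf_j\rangle$. Each $f_j(g,\cdot)$ is a probability vector, and $E_0=O(e(M))$. By $0\le L\le3$ and Lemma 3,
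$$E_{j+1}\le E_j-\tfrac13\|Lf_j\|^2\le\tfrac56E_j+O(\delta).$$
Thus $E_j\le(5/6)^jE_0+O(\delta)$. Also $\|f_{j+1}-f_j\|^2\le E_j/3$.

Take $J=\lceil6\ln(1/\delta)\rceil$ and $f=f_J$. Then
$$\|a_if-f\|\le2\|Q_if\|=O(\sqrt\delta),$$
and the triangle inequality gives
$$\|f-f_0\|^2=O\big(e(M)+J^2\delta\big)=O\big(e(M)+\sqrt\delta\big).$$

Since $|\Lambda|\le p$, the $L^1$ norm of $a_if-f$ is also $O(\sqrt\delta)$. Averaging over $\theta\in(\frac12,\frac23)$, we find a set $Y=\{f>\theta\}$ with
$$\sum_i|Y\triangle a_iY|=O(\sqrt\delta)\,n.$$
This set has at most one point in each fibre. Moreover,
$$\Pr_g[(g,M(g))\notin Y]\le9\|f-f_0\|^2\le\tfrac13.$$

The projection $Z\subseteq G$ of $Y$ therefore has density at least $\frac23$, and $|Z\triangle s_iZ|=O(\sqrt\delta)n$. By (E2), its density is $1-O(\sqrt\delta)$. Let $M'$ have graph $Y$ over $Z$, and let it equal $M$ elsewhere. The last two displays give the two required bounds. ∎

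**Proposition 5.** Let $\ell\ge1$, $\ell!<p$ and $\delta>0$. Let $(\tilde s)_{s\in S}$ be lifts to $G\times[\ell]$ for which all relators hold over at least a $1-\delta$ fraction of $G$. Then the fibres can be renumbered so that, for all but an $O(\sqrt\delta)$ fraction of $g$,
$$\tilde s(g,x)=(s(g),x)\qquad\text{for all }s\in S,\ x\in[\ell].$$

*Proof.* We may assume that $\delta$ is small in terms of $p$. Every orbit of $s\in S$ has size $p$. On each orbit over which $\tilde s^p\ne1$, change $\tilde s$ on one fibre so that $\tilde s^p=1$. This changes $O(\delta)n$ fibres. After multiplying $\delta$ by a constant, we may thus assume that $\tilde s^p=1$ everywhere. Write $\tilde l_i(g,x)=(s_ig,c_i(g)x)$ with $c_i(g)\in\mathrm{Sym}(\ell)$.

Let $\mathcal R$ be the group of all lifts of right multiplications $g\mapsto gh$, where $h\in G$. For two lifts, let $d(\phi,\psi)$ be the fraction of fibres on which they differ. This metric is bi-invariant. Put
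$$e(\phi)=\sum_i d(\phi\tilde l_i,\tilde l_i\phi).$$
Then $e(\phi\psi)\le e(\phi)+e(\psi)$, $e(\phi^{-1})=e(\phi)$, and $e(\tilde r_j)\le3\delta$.

*Step 1: repair.* Write $\phi\in\mathcal R$ as $\phi(g,x)=(gh,M(g)x)$. With $\Lambda=\mathrm{Sym}(\ell)$, define
$$a_i(g,\pi)=\big(s_ig,\ c_i(gh)\,\pi\,c_i(g)^{-1}\big).$$
A word in the $a_i$ holds over $g$ if the same word in the $\tilde l_i$ holds over both $g$ and $gh$. So the $a_i$ form a $2\delta$-triple, and $e(M)=e(\phi)$.

Put $\eta=C\sqrt\delta$ for a large constant $C=C(p)$, and let $\mathcal R_j=\{\phi\in\mathcal R:e(\phi)\le j\eta\}$. By Lemma 4, every member of $\mathcal R_3$ is within distance $\frac12$ of a member of $\mathcal R_1$ that lifts the same map. The constants here do not depend on $h$.

*Step 2: a dichotomy.* Suppose $\phi,\psi\in\mathcal R_3$ lift the same map. If both commute with $\tilde l_i$ on the fibre over $g$, then they agree over $g$ exactly when they agree over $s_ig$. By (E2), there is a constant $C'=C'(p)$ such that
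$$d(\phi,\psi)\le C'\eta\qquad\text{or}\qquad d(\phi,\psi)\ge1-C'\eta.$$
We may assume $C'\eta<p^{-2}$. Call two members of $\mathcal R_3$ *equivalent* if they lift the same map and the first alternative holds. The dichotomy makes this an equivalence relation. By Step 1, every class meets $\mathcal R_1$.

*Step 3: a finite group.* Multiply two classes by multiplying representatives from $\mathcal R_1$. This is well defined by bi-invariance and the dichotomy. For $\phi,\psi,\omega\in\mathcal R_1$, both bracketings of the triple product give the class of $\phi\psi\omega\in\mathcal R_3$. The set $\mathcal R_1$ contains the identity and is closed under inverses. So the classes form a group $\widehat G$.

This group maps homomorphically to the group of right multiplications. The map is onto because $\tilde r_j\in\mathcal R_1$.

Its kernel has order at most $\ell!$. Otherwise take $\ell!+1\le p$ inequivalent lifts of the identity. On each fibre two of them agree. Some pair therefore agrees on at least a $p^{-2}$ fraction of fibres, contradicting Step 2.

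Since $n$ is a power of $p$, a Sylow $p$-subgroup of $\widehat G$ has order $n$ and index less than $p$. By Sylow's theorem it is unique. It meets the kernel trivially, so it maps isomorphically onto the right multiplications. It contains the class of each $\tilde r_j$, because $\tilde r_j^{\,p}=1$.

*Step 4: renumbering.* For $h\in G$, let $\phi_h\in\mathcal R_1$ represent the element of this subgroup that lifts $g\mapsto gh$. Then
$$d(\tilde r_j\phi_h,\phi_{hs_j})\le C'\eta\qquad\text{for all }h,j.$$
By averaging, there is $g_0$ such that $\tilde r_j\phi_h=\phi_{hs_j}$ on the fibre over $g_0$, for every $j$ and all but an $O(\eta)$ fraction of $h$. Give the point $\phi_h(g_0,x)$ the number $x$ in the fibre over $g_0h$. Now $\tilde r_j(g,x)=(gs_j,x)$ outside an $O(\eta)$ fraction of fibres.

In the new numbering, the relators $[l_i,r_j]$ give $c_i(gs_j)=c_i(g)$ for all but an $O(\eta)$ fraction of $g$. By (E2) for right multiplication, $c_i$ equals a constant $\pi_i$ outside an $O(\eta)$ fraction. Some orbit of $l_i$ avoids the exceptional set, so $\pi_i^p=1$. Since $p>\ell$, this forces $\pi_i=1$. ∎

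## 4. Powering to arbitrarily small soundness

A *$k$-local system* over a finite alphabet $\Sigma$ specifies, for each $u\in G$, a constraint on the restriction of an assignment $F:G\to\Sigma$ to $B(u,k)$.

A *step* is one of 24 equally likely maps: the twelve permutations $s^{\pm1}$ with $s\in S$, and twelve copies of the identity. Given an integer $T$, put $R=k+(p+1)T$. The *powered game* is defined as follows.

- Its left and right vertex sets are copies of $G$.
- A label of a left vertex $g$ is an assignment $x_g$ to $B(g,T+R)$ that satisfies the constraints of all $u\in B(g,T)$. We assume that such labels exist.
- A label of a right vertex $u$ is any assignment $y_u$ to $B(u,R)$.
- An edge consists of a right vertex $u$, a sequence of $T$ steps, and a length $j\in\{0,\dots,T-1\}$. Its left endpoint $g$ is reached from $u$ by the first $j$ steps. The edge is satisfied if $x_g|_{B(u,R)}=y_u$.

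Every vertex has degree $T\cdot24^T$. The *value* of the game is the largest fraction of edges satisfied by a labelling.

**Theorem 6.** Let $0<\gamma<1$, and let $p\ge17$ be a prime with $p>\lfloor4/\gamma\rfloor!$. For every $k$ and $\zeta>0$ there is $T$, independent of $m$ and $\Sigma$, with the following property. If every assignment violates at least a $\zeta$ fraction of the constraints of a $k$-local system, then its powered game has value at most $\gamma$.

The prime $p$ does not depend on $k$ or $\zeta$. This matters because, in our application, $k$ and $\zeta$ depend on $p$.

*Proof.* Suppose a labelling satisfies more than a $\gamma$ fraction of edges. Below, "almost all" means all but a fraction that tends to zero as $T\to\infty$, at a rate depending only on $p,\gamma,k$. If a property holds at almost all vertices, then it holds throughout almost all balls of any fixed radius. We will construct an assignment satisfying almost all constraints, which is a contradiction for large $T$.

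Let $\Omega_u$ be the distribution of the left endpoint of a random edge at $u$. For $j\le R$, let $\nu_u^j$ be the distribution of $x_g|_{B(u,j)}$ for $g\sim\Omega_u$. Norms of distributions are ordinary $\ell^2$ norms unless marked otherwise.

*Step 1: choosing a radius.* Restriction can only increase collision probability. So the numbers $P_j=\mathbb E_u\|\nu_u^j\|^2\in[0,1]$ are nonincreasing in $j$. Split $[k,R]$ into $T$ intervals of length $p+1$. One of them, say $[r-p,r+1]$, satisfies
$$P_{r-p}-P_{r+1}\le1/T.$$

Let $r-p\le j\le r$, and let $v$ be obtained from $u$ by one step, possibly the identity. Let $\omega_{v,u}^j$ be the distribution of $x_g|_{B(u,j+1)}$ for $g\sim\Omega_v$. Restricting it to $B(v,j)$ gives $\nu_v^j$.

Its average $\bar\omega_u^j$ over a random step uses walk lengths $1,\dots,T$ instead of $0,\dots,T-1$. Hence $\|\bar\omega_u^j-\nu_u^{j+1}\|_1\le2/T$. It follows that
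$$\mathbb E_{u,v}\big[\|\nu_v^j\|^2-\|\omega_{v,u}^j\|^2\big]+\mathbb E_{u,v}\|\omega_{v,u}^j-\bar\omega_u^j\|^2=P_j-\mathbb E_u\|\bar\omega_u^j\|^2\le\frac5T.$$
Both quantities averaged on the left are nonnegative. Put $\xi=T^{-1/4}$. By Markov's inequality, almost all $u$ satisfy, for all these $j$ and $v$,
$$\|\omega_{v,u}^j-\nu_u^{j+1}\|_\infty\le\xi,\qquad \|\nu_v^j\|^2-\|\omega_{v,u}^j\|^2\le\xi^2.\tag{1}$$

Assume (1). Suppose an atom of $\nu_v^j$ has mass $a$, and its heaviest extension has mass $a'$ under $\omega_{v,u}^j$. The second inequality gives $(a-a')^2\le a^2-aa'\le\xi^2$. So all but $\xi$ of the atom's mass lies on its heaviest extension.

*Step 2: lists.* Put $\theta=\gamma/4$ and assume $4\xi<\theta$. Each distribution has at most $2/\theta$ atoms of mass at least $\theta/2$. By averaging, we can therefore choose $\theta'\in[\theta,2\theta]$ such that almost all $u$ satisfy:

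$$\text{for }r-p\le j\le r+1,\text{ no atom of }\nu_u^j\text{ has mass in }[\theta'-2\xi,\theta'+2\xi].\tag{2}$$

Define the lists $\mathcal L_u^j=\{z:\nu_u^j(z)\ge\theta'\}$. Call $u$ *good* if (1) holds at $u$, and (2) holds at $u$ and its neighbours. For good $u$ and the same $j,v$ as above, we claim that
$$\text{restriction is a bijection }\mathcal L_u^{j+1}\to\mathcal L_v^j.\tag{3}$$

Indeed, a member of $\mathcal L_u^{j+1}$ has mass greater than $\theta'+\xi$ under $\omega_{v,u}^j$. So its restriction lies in $\mathcal L_v^j$, and it is the only extension of that restriction with mass greater than $\xi$. Conversely, a member of $\mathcal L_v^j$ has mass greater than $\theta'+2\xi$. Its heaviest extension has mass greater than $\theta'+\xi$ under $\omega_{v,u}^j$, and hence lies in $\mathcal L_u^{j+1}$. This proves (3).

By (3), $|\mathcal L_u^r|=|\mathcal L_u^{r+1}|=|\mathcal L_v^r|$ for every good $u$ and each neighbour $v$. By (E2), almost all lists $\mathcal L_u^r$ have the same size $\ell\le4/\gamma$. From now on, include $|\mathcal L_u^r|=\ell$ in the definition of good.

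The fraction of satisfied edges is $\mathbb E_u\nu_u^R(y_u)\le\mathbb E_u\|\nu_u^r\|_\infty$, and it exceeds $\gamma$. So for at least a $\gamma/2$ fraction of $u$, the distribution $\nu_u^r$ has an atom of mass at least $\gamma/2\ge\theta'$. Hence $\ell\ge1$.

*Step 3: an approximate cover.* Identify each list $\mathcal L_u^r$ of size $\ell$ with $[\ell]$. For good $u$ and $s\in S$, define $\tilde s$ over $u$ by the bijections
$$\mathcal L_u^r\longleftarrow\mathcal L_u^{r+1}\longrightarrow\mathcal L_{s(u)}^r.$$
Over other vertices use arbitrary bijections. Two assignments matched over a good vertex agree on their common domain.

Suppose every vertex of $B(u,p)$ is good. Transporting a member of $\mathcal L_u^r$ along a relator then preserves its restriction to $B(u,r-p)$. By repeated use of (3) with $v=u$, this restriction determines the member. Thus all relators hold over almost all $u$.

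*Step 4: a global assignment.* Apply Proposition 5. Let $z_u\in\mathcal L_u^r$ be the member numbered 1 after renumbering. For almost all $u$, the assignments $z_u$ and $z_v$ are defined and agree on their common domain for every neighbour $v$.

Set $F(u)=z_u(u)$ where this is defined, and choose $F(u)$ arbitrarily elsewhere. For almost all $u$, the preceding agreement holds throughout $B(u,k)$. For such $u$ and any $w\in B(u,k)$, follow a shortest path from $u$ to $w$. Since $r\ge k$, the vertex $w$ lies in every domain along this path. Hence $z_u(w)=F(w)$.

Finally, $z_u$ is a restriction of some label $x_g$ with $u\in B(g,T)$. So $F$ satisfies the constraint of $u$. ∎

## 5. A hard linear system on the graph

We use quantum Tanner codes [LZ22] on a left-right Cayley complex [DELLM22, PK22]. Hopkins and Lin proved the corresponding expansion property for complexes built from Ramanujan graphs. We need it for our group $G$, so we include a proof. It follows the local-minimality method of [PK22, DHLV23].

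### Local codes

Let $C_1,C_2\subseteq\mathbb F_2^\Delta$ be linear codes. Then $C_1\otimes C_2$ consists of the matrices with columns in $C_1$ and rows in $C_2$. The space $(C_1^\perp\otimes C_2^\perp)^\perp$ consists of the sums $x=x'+x''$, where $x'$ has columns in $C_1$ and $x''$ has rows in $C_2$.

The pair is *$\kappa$-product-expanding* if every such $x$ has a decomposition for which its Hamming weight satisfies
$$|x|\ge\kappa\Delta\big(\#\{\text{nonzero columns of }x'\}+\#\{\text{nonzero rows of }x''\}\big).$$

**Theorem (Kalachev–Panteleev [KP22, Theorem 1]; independently [DHLV23]).** For every $\beta<1$ there is $\kappa>0$ such that a uniformly random pair of subspaces of $\mathbb F_2^\Delta$, of prescribed dimensions at most $\beta\Delta$, is $\kappa$-product-expanding with probability tending to 1 as $\Delta\to\infty$.

The duals of uniformly random subspaces are uniformly random. We can therefore fix $\kappa\in(0,1]$, an integer $h$, and codes $C_1,C_2$ of length $\Delta=(3p)^h$ and dimension $\lfloor\Delta/2\rfloor$, such that:

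- both $(C_1,C_2)$ and $(C_1^\perp,C_2^\perp)$ are $\kappa$-product-expanding;
- $(5/6)^h\le\kappa/8$.

These choices do not depend on $m$.

### The square complex

Let $a_1,\dots,a_\Delta\in G$ list, with multiplicity, the products of $h$ elements of the form $s_i^j$. By (E1), the average of their left multiplications has norm at most $\kappa/8$ on functions of mean zero. The same holds on the right.

The vertex set is $G\times\{00,01,10,11\}$. Types $00$ and $11$ are *even*, and the other two are *odd*. For $g\in G$ and $\alpha,\beta\in[\Delta]$, there is a square $(g,\alpha,\beta)$ with corners
$$(g,00),\quad(a_\alpha g,10),\quad(ga_\beta,01),\quad(a_\alpha ga_\beta,11).$$
A horizontal edge labelled $\alpha$ joins $(g,0j)$ to $(a_\alpha g,1j)$. A vertical edge labelled $\beta$ joins $(g,i0)$ to $(ga_\beta,i1)$. Parallel edges with different labels are distinct, and the sides of the square $(g,\alpha,\beta)$ carry the labels $\alpha$ and $\beta$.

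Each vertex lies in exactly one square for each $(\alpha,\beta)$, so its squares form a $\Delta\times\Delta$ array. The squares on a horizontal edge form the same row at both endpoints. Those on a vertical edge form the same column.

Consider $\mathbb F_2$-valued functions on squares. Let $Z_{\rm ev}$ be spanned by the matrices of $C_1\otimes C_2$ placed at even vertices. Let $Z_{\rm od}$ be spanned by the matrices of $C_1^\perp\otimes C_2^\perp$ placed at odd vertices. The squares shared by an even and an odd vertex form whole rows or whole columns. Hence $Z_{\rm ev}\perp Z_{\rm od}$.

An *edge word* $y$ assigns a word $y_e\in C_2$ to each horizontal edge and a word $y_e\in C_1$ to each vertical edge. Regard $y_e$ as a function supported on the squares of $e$. Put $\partial y=\sum_ey_e$, and let $|y|$ be the number of edges with $y_e\ne0$.

A *move* at a vertex adds the rows and columns of one matrix in $C_1\otimes C_2$ to the $2\Delta$ edges at that vertex. It preserves $\partial y$. Call $y$ *reduced* if no move decreases $|y|$.

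**Lemma 7.** If $y$ is reduced and $|y|\le\kappa n/8$, then $|y|\le8|\partial y|/\kappa$.

*Proof.* Let $d(v)$ count the nonzero edges at $v$, and let $z(v)$ count the squares at $v$ on which $\partial y\ne0$. Any two column-plus-row decompositions of $\sum_{e\ni v}y_e$ differ by a move. Since $y$ is reduced, this matrix has weight at least $\kappa\Delta d(v)$.

Each square in its support either is counted by $z(v)$, or has a nonzero side not containing $v$. An edge from $v$ to $w$ and a perpendicular edge at $w$ determine a square. So, counting neighbours with multiplicity,
$$\kappa\Delta\,d(v)\le z(v)+\sum_{w\sim v}d(w).\tag{4}$$

Let $d_X$ be the restriction of $d$ to type $X$, and use unnormalized norms. The support of $d_X$ has size at most $|y|$, so $\|d_X\|_1\le|y|^{1/2}\|d_X\|_2$. An ordered pair $X,Y$ of adjacent types therefore contributes at most
$$\Delta\Big(\frac\kappa8\|d_X\|_2\|d_Y\|_2+\frac{\|d_X\|_1\|d_Y\|_1}{n}\Big)\le\frac{\kappa\Delta}4\|d_X\|_2\|d_Y\|_2$$
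to $\sum_v\sum_{w\sim v}d(v)d(w)$. Each type is adjacent to two others, so the whole sum is at most $\kappa\Delta\|d\|_2^2/2$.

Multiply (4) by $d(v)$ and sum. Since $d(v)\le2\Delta$ and $\sum_vz(v)=4|\partial y|$, we get $\kappa\Delta\|d\|_2^2/2\le8\Delta|\partial y|$. Finally, $\|d\|_2^2\ge\sum_vd(v)=2|y|$. ∎

For a function $f$ on squares, let $w_{\rm od}(f)$ count the odd vertices at which $f$ is not orthogonal to $C_1^\perp\otimes C_2^\perp$. Let $w_{\rm ev}(f)$ count the even vertices at which it is not orthogonal to $C_1\otimes C_2$. Put
$$\rho=\frac{\kappa}{32\Delta},\qquad K=\frac{9\Delta^3}{\kappa}.$$

**Lemma 8.** If $|f|\le\rho n$, then, in Hamming distance,
$$\operatorname{dist}(f,Z_{\rm ev})\le Kw_{\rm od}(f),\qquad\operatorname{dist}(f,Z_{\rm od})\le Kw_{\rm ev}(f).$$

*Proof.* We prove the first inequality. The second follows by exchanging the parities and replacing the codes by their duals.

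Put $w=w_{\rm od}(f)$. Every edge has exactly one odd endpoint. At each odd vertex that is not counted by $w$ and where $f$ is nonzero, decompose the matrix of $f$ into columns in $C_1$ and rows in $C_2$. Put zero on all other edges. This defines an edge word $y$ with $|y|\le4\Delta|f|\le\kappa n/8$.

Let $\pi(y)$ be the sum of $y_e$ over the edges at vertices of type $01$. Both $\pi(y)$ and the corresponding sum for type $10$ equal $f$ outside the squares of the $w$ exceptional vertices. Hence
$$|f+\pi(y)|\le\Delta^2w,\qquad|\partial y|\le\Delta^2w.$$

A move at an odd vertex preserves $\pi(y)$. A move at an even vertex changes it by an element of $Z_{\rm ev}$. Apply weight-decreasing moves until a reduced word $y'$ is reached. Lemma 7 gives $|\pi(y')|\le\Delta|y'|\le8\Delta^3w/\kappa$. So $\pi(y)+\pi(y')\in Z_{\rm ev}$ is within distance $Kw$ of $f$. ∎

### The base system

By comparing dimensions, choose a matrix
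$$b_0\in(C_1\otimes C_2)^\perp\setminus(C_1^\perp\otimes C_2^\perp),$$
and put $b(g,\alpha,\beta)=b_0(\alpha,\beta)$. Then $b\perp Z_{\rm ev}$.

Also $b\notin Z_{\rm od}$. Indeed, the map $f\mapsto\sum_gf(g,\cdot,\cdot)$ sends $Z_{\rm od}$ into $C_1^\perp\otimes C_2^\perp$, and it sends $b$ to $b_0$ because $n$ is odd. This is a variant of the parity argument in [GK23].

The base system has a block of unknowns $X_v\in C_1^\perp\otimes C_2^\perp$ for each odd vertex $v$. For each square $\sigma$ with odd corners $v,v'$, it has the equation
$$X_v(\sigma)+X_{v'}(\sigma)+b(\sigma)=0.$$
The sum of the equations in the support of $f$ is the affine form
$$E_f=\sum_{v\text{ odd}}\langle f,X_v\rangle+\langle f,b\rangle.$$
The *width* of an affine form is the number of blocks on which it depends. Thus $E_f$ has width $w_{\rm od}(f)$, and $E_f=0$ for $f\in Z_{\rm ev}$. Define
$$\mathcal D=\{E_f:|f|\le\rho n/2\}.$$

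**Lemma 9.**

(a) Every assignment violates more than $\rho n$ equations.

(b) The constant form $1$ is not in $\mathcal D$.

(c) If $E,E'\in\mathcal D$ and $E+E'$ has width at most $\rho n/(2K)$, then $E+E'\in\mathcal D$.

*Proof.* (a) The indicator $f$ of the violated equations lies in $b+Z_{\rm od}$. So $w_{\rm ev}(f)=0$ and $f\notin Z_{\rm od}$. Lemma 8 forces $|f|>\rho n$.

(b) If $|f|\le\rho n$ and $E_f$ has width zero, then Lemma 8 gives $f\in Z_{\rm ev}$. So $E_f=0$.

(c) Write $E+E'=E_f$ with $|f|\le\rho n$. By Lemma 8, adding an element of $Z_{\rm ev}$ reduces the weight of $f$ to at most $\rho n/2$. This does not change $E_f$. ∎

## 6. Proof of Theorems 1 and 2

Fix $q\ge1$ and $0<\varepsilon<1$. Put $\gamma=\varepsilon^2$, choose $p$ as in Theorem 6, and build the base system.

Regard an assignment as the function $F(g)=(X_{(g,01)},X_{(g,10)})$ on $G$. Let the constraint of $u$ be the conjunction of the $\Delta^2$ equations of the squares $(u,\alpha,\beta)$. This is a $k$-local system with $k=hp$. By Lemma 9(a), every assignment violates at least a $\zeta=\rho/\Delta^2$ fraction of its constraints.

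Take $T$ from Theorem 6, so that the powered game has value at most $\varepsilon^2$. All constants are now fixed, and $m$ is large.

The label set $\mathcal X_g$ of a left vertex is defined by a bounded number of base equations. By Lemma 9(b), it is a nonempty affine space. Let $d$ be a constant bounding the bit length of all labels. Choose affine surjections $\iota_g:\mathbb F_2^d\to\mathcal X_g$, and pad right labels with zeros to length $d$. For an edge $e$ between $g$ and $u$, the map $x\mapsto\iota_g(x)|_{B(u,R)}$ then has the form
$$x\mapsto M_ex+c_e.$$

### Construction

We use the Hadamard-code version [Kho01] of the tests in [Hås01, ST00], with an analysis following [HW03].

The variables are the entries of tables
$$U_u^i,\ V_e^j,\ W_g^{ij}:\mathbb F_2^d\to\mathbb F_2.$$
Here $i,j\in[q]$, and $u$, $e$, $g$ range over right vertices, edges and left vertices respectively.

There is one $q$-constraint for each choice of a right vertex $u$, edges $e_1,\dots,e_q$ at $u$, and vectors $\alpha_1,\dots,\alpha_q,\beta_1,\dots,\beta_q\in\mathbb F_2^d$. Writing $g_j$ for the left endpoint of $e_j$, its equations are
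$$U_u^i(\beta_i)+V_{e_j}^j(\alpha_j)+W_{g_j}^{ij}\big(\alpha_j+M_{e_j}^{\mathsf T}\beta_i\big)=\langle\beta_i,c_{e_j}\rangle\qquad(i,j\in[q]).\tag{5}$$

The variables of a constraint are distinct, and they determine the choices that produced it. Each variable occurs a bounded number of times.

The number of variables is a fixed multiple of $n$, and consecutive values of $n$ have ratio $p^8$. Given a large $N$, take the largest instance that fits and add unused variables. Then $n=\Theta(N)$.

Each constraint is computed by a bounded number of operations in $G$ and by linear algebra of bounded size. Here $\iota_g$ is chosen by a fixed deterministic rule, and the local codes and $b_0$ are constants. This takes time $\operatorname{poly}(m)=\operatorname{polylog}N$. Properties 3 and 4 follow.

### Soundness

Fix an assignment to the tables and choose a random constraint. Let $\sigma_{ij}$ be $1$ if equation $(i,j)$ holds, and $-1$ otherwise. The fraction of satisfied constraints is
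$$2^{-q^2}\sum_{J\subseteq[q]^2}\mathbb E\prod_{(i,j)\in J}\sigma_{ij}.$$
It suffices to bound each expectation with $J\ne\emptyset$ by $\varepsilon$.

Choose $(i,j)\in J$. Fix all random choices except $u$, $e=e_j$, $\alpha=\alpha_j$ and $\beta=\beta_i$. For the other edges, this means fixing their step sequences and lengths, which are independent of $u$. The edge $e$ remains uniformly distributed. Let $g$ be its left endpoint.

The factors $\sigma_{ij'}$ with $j'\ne j$ now depend only on $(u,\beta)$. The factors $\sigma_{i'j'}$ with $i'\ne i$ depend only on $(e,\alpha)$. So the product has the form
$$\varphi_u(\beta)\,\psi_e(\alpha)\,w_g(\alpha+M_e^{\mathsf T}\beta)\,(-1)^{\langle\beta,c_e\rangle},$$
where $\varphi_u$, $\psi_e$ and $w_g=(-1)^{W_g^{ij}}$ take values $\pm1$. By Fourier expansion, Cauchy–Schwarz and Parseval, its average over $\alpha,\beta$ is
$$\sum_x\hat\psi_e(x)\,\hat w_g(x)\,\hat\varphi_u(M_ex+c_e)\le\Big(\sum_x\hat w_g(x)^2\,\hat\varphi_u(M_ex+c_e)^2\Big)^{1/2}.\tag{6}$$

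Label each left vertex $g$ by $\iota_g(x)$, choosing $x$ with probability $\hat w_g(x)^2$. Independently, label each right vertex $u$ by choosing $y$ with probability $\hat\varphi_u(y)^2$ and discarding the padding coordinates.

The sum on the right of (6) is at most the probability that this labelling satisfies $e$. Its average over $e$ is therefore at most $\varepsilon^2$. By Jensen's inequality, the average of (6) is at most $\varepsilon$. So at most a $2^{-q^2}+\varepsilon$ fraction of the constraints is satisfied, which is property 1.

### The pseudo-expectation

Associate an affine form in the base unknowns with each variable, as follows. Let $x_g\in\mathbb F_2^d$ be an affine function of $F|_{B(g,T+R)}$ that is a right inverse of $\iota_g$ on $\mathcal X_g$. Let $y_u$ be the padded restriction $F|_{B(u,R)}$. Put
$$\lambda\big(U_u^i(\beta)\big)=\langle\beta,y_u\rangle,\qquad\lambda\big(V_e^j(\alpha)\big)=\lambda\big(W_g^{ij}(\alpha)\big)=\langle\alpha,x_g\rangle,$$
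where $g$ is the left endpoint of $e$. Each of these forms has width at most $w=2\cdot13^{T+R}$. For a set $I$ of variables, let $\lambda_I$ be the sum of their forms.

Consider an equation (5), with variable set $J$ and right side $c$. Then
$$\lambda_J+c=\langle\beta_i,\ y_u+M_{e_j}x_{g_j}+c_{e_j}\rangle.$$
This form vanishes on every solution of the consistent, bounded set of base equations defining $\mathcal X_{g_j}$. It is therefore a sum of some of those equations. For large $m$, this gives
$$\lambda_J+c\in\mathcal D.\tag{7}$$

We now follow [Gri01, Sch08]. Let $D=\lfloor\rho n/(2Kw)\rfloor=\Omega(N)$. For $|I|\le D$, define
$$\tilde{\mathbb E}\chi_I=\begin{cases}1&\text{if }\lambda_I\in\mathcal D,\\-1&\text{if }\lambda_I+1\in\mathcal D,\\0&\text{otherwise.}\end{cases}$$
By Lemma 9(b) and (c), the first two cases are exclusive. Clearly $\tilde{\mathbb E}1=1$.

Suppose $|I|,|J|,|I\triangle J|\le D$ and $\lambda_J+c\in\mathcal D$. By Lemma 9(c), a form $\lambda_I+c'$ lies in $\mathcal D$ exactly when $\lambda_{I\triangle J}+c+c'$ does. Hence, for sets of these sizes,
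$$\tilde{\mathbb E}\chi_J\ne0\quad\Longrightarrow\quad\tilde{\mathbb E}\chi_{I\triangle J}=\tilde{\mathbb E}\chi_I\cdot\tilde{\mathbb E}\chi_J.\tag{8}$$
Together, (7) and (8) show that $\tilde{\mathbb E}$ satisfies every equation.

It remains to check positivity. For sets of size at most $D/2$, write $I\sim I'$ if $\tilde{\mathbb E}\chi_{I\triangle I'}\ne0$. By (8), this is an equivalence relation. Within the class of a set $I_0$, (8) also gives
$$\tilde{\mathbb E}\chi_{I\triangle I'}=\tilde{\mathbb E}\chi_{I\triangle I_0}\cdot\tilde{\mathbb E}\chi_{I'\triangle I_0}.$$
So the moment matrix $(\tilde{\mathbb E}\chi_{I\triangle I'})_{I,I'}$ is block diagonal, and each block has the form $vv^{\mathsf T}$. It is positive semidefinite. This proves property 2, and with it Theorems 1 and 2. ∎

## References

- [BM24] M. Bafna, D. Minzer. Characterizing direct product testing via coboundary expansion. STOC 2024.
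- [BMVY25] M. Bafna, D. Minzer, N. Vyas, Z. Yun. Quasi-linear size PCPs with small soundness from HDX. STOC 2025.
- [Bog05] A. Bogdanov. Gap amplification fails below 1/2. Comment on ECCC TR05-046, 2005.
- [DD23] Y. Dikstein, I. Dinur. Agreement theorems for high dimensional expanders in the low acceptance regime: the role of covers. arXiv:2308.09582.
- [DELLM22] I. Dinur, S. Evra, R. Livne, A. Lubotzky, S. Mozes. Locally testable codes with constant rate, distance, and locality. arXiv:2111.04808.
- [DFHT21] I. Dinur, Y. Filmus, P. Harsha, M. Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. arXiv:2009.05218.
- [DHLV23] I. Dinur, M.-H. Hsieh, T.-C. Lin, T. Vidick. Good quantum LDPC codes with linear time decoders. STOC 2023.
- [Din07] I. Dinur. The PCP theorem by gap amplification. J. ACM, 2007.
- [DOV26] Y. Dikstein, I. Oppenheim, I. Valentiner-Branth. Polynomial swap coboundary expansion with applications to LTCs and PCPs. arXiv:2611.16295.
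- [EJ10] M. Ershov, A. Jaikin-Zapirain. Property (T) for noncommutative universal lattices. Invent. Math., 2010.
- [GJ26] W. Gay, F. G. Jeronimo. Constant-query PCPs of length O(n log n) for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
- [GK23] L. Golowich, T. Kaufman. NLTS Hamiltonians and strongly-explicit SoS lower bounds from low-rate quantum LDPC codes. arXiv:2311.09503.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci., 2001.
- [Hås01] J. Håstad. Some optimal inapproximability results. J. ACM, 2001.
- [HL22] M. Hopkins, T.-C. Lin. Explicit lower bounds against Ω(n)-rounds of Sum-of-Squares. arXiv:2204.11469.
- [HW03] J. Håstad, A. Wigderson. Simple analysis of graph tests for linearity and PCP. Random Structures & Algorithms, 2003.
- [Kho01] S. Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. FOCS 2001.
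- [KP22] G. Kalachev, P. Panteleev. Two-sided robustly testable codes. arXiv:2206.09973.
- [KT19] G. Kun, A. Thom. Inapproximability of actions and Kazhdan's property (T). Preprint, 2019.
- [Kun16] G. Kun. On sofic approximations of property (T) groups. Preprint, 2016.
- [LZ22] A. Leverrier, G. Zémor. Quantum Tanner codes. FOCS 2022.
- [PK22] P. Panteleev, G. Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. STOC 2022.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain k-CSPs. FOCS 2008.
- [ST00] A. Samorodnitsky, L. Trevisan. A PCP characterization of NP with optimal amortized query complexity. STOC 2000.
- [Tul09] M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.
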